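\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\loc{{\operatorname{loc}}}
\newcommand\df{{\operatorname{def}}}
\newcommand\LL{{\mathcal{L}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Unconditional uniqueness for mass-critical NLS]{Unconditional uniqueness and non-uniqueness for the focusing mass-critical non-linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

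\begin{abstract}
We settle the question of unconditional uniqueness in $L^2_x(\R^d)$ for the equation $iu_t+\Delta u=-|u|^{4/d}u$ in all dimensions $d\geq4$. For $d\geq5$ we show, with no symmetry assumption, that every solution in $C^0_tL^2_x$ belongs to the Strichartz class and is therefore unique. More generally, a weak solution in $L^\infty_tL^2_x$ can leave the Strichartz class only at times where its mass has a defect of at least the ground state mass $M(Q)$, and this constant is optimal. In these dimensions this proves two conjectures of Tao, and gives global existence and uniqueness in his class of semi-strong solutions. For $d=4$ both conjectures are false, even for spherically symmetric solutions of small mass. In that dimension every finite mass datum has infinitely many global solutions in $C^0_tL^2_x$, and there are non-zero such solutions with compact support in spacetime.
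\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}

Let $I$ be an interval with non-empty interior and let $t_0\in I$. We study solutions $u:I\times\R^d\to\C$ of the focusing mass-critical non-linear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\LL u:=iu_t+\Delta u=F(u),\qquad u(t_0)=u_0,\qquad F(z):=-|z|^{4/d}z,
\end{equation}
about which we know only that the mass $M(u(t)):=\int_{\R^d}|u(t,x)|^2\,dx$ is locally bounded. We take $d\geq4$, this being the range in which finite mass makes $F(u)$ locally integrable. The equation is understood in the integral form
\begin{equation}\label{integral}
u(t)=e^{i(t-t_0)\Delta}u_0-i\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds.
\end{equation}
The ground state, that is the positive radial Schwartz solution of $\Delta Q+Q^{1+4/d}=Q$, is denoted by $Q$. Throughout the paper
$$ r:=\frac{2d}{d-2},\qquad\text{and}\qquad p:=\frac{2d}{d-4}\quad\text{if } d\geq5, $$
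a prime on an exponent denotes the dual exponent, and implied constants may depend on $d$.

\subsection{Five classes of solution}

We follow the terminology of Tao \cite{tao}.

\begin{definition}[Solution classes]
A \emph{weak solution} is a function $u\in L^\infty_{t,\loc}L^2_x(I\times\R^d)$ satisfying \eqref{integral}. It is \emph{strong} if it lies in $C^0_tL^2_x$, and of \emph{Strichartz class} if it lies in $C^0_tL^2_x\cap L^2_{t,\loc}L^r_x$. It is \emph{semi-strong} if it is strong on some $I\cap[t,t+\eps)$ for each $t\in I$ with $t\geq t_0$, and on some $I\cap(t-\eps,t]$ for each $t\in I$ with $t\leq t_0$. \emph{Semi-Strichartz} solutions are defined in the same way from the Strichartz class.

A time $t\in I$ is \emph{regular} for a weak solution $u$ if $u$ is of Strichartz class on a neighbourhood of $t$ in $I$, and \emph{singular} otherwise.
\end{definition}

For a weak solution we have $F(u)\in L^\infty_{t,\loc}L^{2d/(d+4)}_x\subset L^\infty_{t,\loc}H^{-3}_x$. Hence \eqref{integral} defines $u(t)$ at every time, and $t\mapsto u(t)$ is weakly continuous in $L^2_x$. Expanding the square, we see that the \emph{mass defect}
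\begin{equation}\label{defect}
\df_u(t):=\limsup_{t'\to t}M(u(t'))-M(u(t))=\limsup_{t'\to t}M(u(t')-u(t))
\end{equation}
is non-negative, and vanishes exactly when $u$ is strongly continuous at $t$. Here $t'$ ranges over $I$.

We will use the standard local theory \cite{caz}, \cite{keeltao} freely. Each $u_0\in L^2_x$ has a unique maximal Strichartz class solution. This solution conserves mass, is global if the mass is small, and can be continued as long as its $L^{2(d+2)/d}_{t,x}$ norm is finite. Weak solutions, on the other hand, are not unique.

\begin{example}\label{pc}
Let $u(t,x):=t^{-d/2}e^{-i/t}e^{i|x|^2/4t}Q(x/t)$ for $t>0$, and $u(t):=0$ for $t\leq0$. Since $u(t)$ tends weakly to zero as $t\to0^+$, this is a global weak solution with $u(0)=0$. Its only singular time is $0$, and $\df_u(0)=M(Q)$.
\end{example}

The main results of \cite{tao} include the following.

\begin{theorem}[Tao]\label{taothm}
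Let $d\geq4$, $u_0\in L^2_x(\R^d)$ and $t_0\in\R$.
\begin{itemize}
\item[(a)] Problem \eqref{nls} has a global semi-Strichartz solution, of which every semi-Strichartz solution is a restriction. Its mass is non-increasing for $t\geq t_0$ and non-decreasing for $t\leq t_0$.
\item[(b)] Suppose $d\geq5$. A spherically symmetric strong (resp.\ semi-strong) solution is of Strichartz (resp.\ semi-Strichartz) class. More generally, there is a small $\eps_d>0$ such that a spherically symmetric weak solution with $\df_u\leq\eps_d$ everywhere is of Strichartz class.
\end{itemize}
\end{theorem}

Tao tentatively conjectured that strong solutions are unique without any symmetry, a property known as \emph{unconditional uniqueness}. He also conjectured that the threshold in (b) is $M(Q)$, and expected (b) to extend to $d=4$. Finally, he asked whether a non-zero weak solution can vanish at both ends of a compact interval.

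Unconditional uniqueness in $H^s_x$ has been studied extensively since the work of Kato \cite{kato}; see \cite{ft}, \cite{rogers}, \cite{wt}, \cite{hanfang}, \cite{luxu}. For scaling-critical powers in dimensions $d\geq5$, Han and Fang \cite{hanfang} obtained it for $s_0(d)<s<1$ with an explicit $s_0(d)>0$. Recently Luo and Zheng \cite{luozheng} treated the cubic equation in $\dot H^{1/2}(\R^3)$, and Chen, Holmer and Shen \cite{chs} proved uniqueness of weak solutions to the defocusing energy-critical equation in dimensions three and four. These arguments draw on the positive regularity of the solution. As far as we know, Theorem \ref{taothm}(b) has remained the best result for \eqref{nls} in $L^2_x$.

\subsection{Dimensions five and higher}

Our first result removes the symmetry and identifies the threshold, at each individual time.

\begin{theorem}[Quantisation of the mass defect]\label{main}
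Let $d\geq5$ and let $u$ be a weak solution to \eqref{nls}. Then $\df_u(t)\geq M(Q)$ at every singular time $t$. The singular times form a closed, nowhere dense subset of $I$.
\end{theorem}

Example \ref{pc} shows that $M(Q)$ cannot be increased, here or in the next three statements.

\begin{theorem}[Unconditional uniqueness]\label{uncond}
Let $d\geq5$. For a weak solution $u$ to \eqref{nls}, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $u$ is of Strichartz class;
\item[(ii)] $u$ is strong;
\item[(iii)] $M(u(t))$ is independent of $t$;
\item[(iv)] $M(u(t))$ is continuous in $t$;
\item[(v)] $\df_u(t)<M(Q)$ for all $t\in I$.
\end{itemize}
In particular, \eqref{nls} has at most one strong solution on $I$.
\end{theorem}

\begin{theorem}[Global existence and uniqueness of semi-strong solutions]\label{semi}
Let $d\geq5$, $u_0\in L^2_x(\R^d)$ and $t_0\in\R$. Then \eqref{nls} has exactly one global semi-strong solution. It has at most $M(u_0)/M(Q)$ singular times on each side of $t_0$. A weak solution $u$ to \eqref{nls} on $I$ is the restriction of this solution if and only if
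\begin{equation}\label{onesided}
\begin{split}
\limsup_{t'\to t^+}M(u(t'))&<M(u(t))+M(Q)\quad\text{for } t_0\leq t<\sup I,\\
\limsup_{t'\to t^-}M(u(t'))&<M(u(t))+M(Q)\quad\text{for } \inf I<t\leq t_0.
\end{split}
\end{equation}
\end{theorem}

\begin{corollary}[Weak-strong uniqueness]\label{ws}
Let $d\geq5$, and let $u$ be a weak solution to \eqref{nls} with $\sup_tM(u(t))<M(u_0)+M(Q)$. Then $u$ agrees with the maximal Strichartz class solution wherever both are defined.
\end{corollary}

The corollary applies, for instance, to the weak solutions obtained by vanishing viscosity, for which $M(u(t))\leq M(u_0)$. The method also gives results for two related equations.

\begin{theorem}[Other nonlinearities]\label{other}
Let $d\geq5$.
\begin{itemize}
\item[(i)] Every weak solution of the defocusing equation $\LL u=|u|^{4/d}u$ is of Strichartz class. Thus each $u_0\in L^2_x$ has exactly one global weak solution.
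\item[(ii)] Let $0\leq s<d/2$, $0<\alpha\leq4/(d-2s)$ and $\mu\in\C$. Two solutions of $\LL u=\mu|u|^\alpha u$ in $C^0_tH^s_x(I\times\R^d)$ that agree at one time are equal.
\end{itemize}
\end{theorem}

The difficulty in all of these results is that $F(u)$ lies only in $L^{p'}_x$, one derivative short of the space $L^{r'}_x$ required by the endpoint Strichartz estimate. We recover this derivative from the fact that $u$ has finite mass at \emph{both} ends of a time interval. An exact identity isolates the singular part of the Duhamel integral and expresses it through the final mass. What remains can be estimated by the method of Keel and Tao \cite{keeltao}, precisely when $d\geq5$. This is done in Section \ref{smooth-sec}. In Section \ref{potential-sec} we deduce that a time with small defect is regular. In Section \ref{proof-sec} we raise the threshold to $M(Q)$ by means of Dodson's scattering theorem \cite{dodson2}.

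\subsection{Dimension four}

When $d=4$ each of Theorems \ref{main}, \ref{uncond} and \ref{semi} fails, and no smaller positive threshold can take the place of $M(Q)$.

\begin{theorem}[Non-uniqueness]\label{four}
Let $d=4$ and $\eps>0$.
\begin{itemize}
\item[(i)] There is a spherically symmetric $\phi$ with $M(\phi)<\eps$ such that $e^{it}\phi$ is a strong solution for which every time is singular.
\item[(ii)] For every $u_0\in L^2_x(\R^4)$ and $t_0\in\R$, problem \eqref{nls} has infinitely many global strong solutions.
\item[(iii)] For every non-empty open set $\Omega\subset\R\times\R^4$ there is a non-zero global strong solution with compact support in $\Omega$ and with $\sup_tM(u(t))<\eps$.
\end{itemize}
\end{theorem}

For small $\eps$, the solution in (i) and the Strichartz class solution with datum $\phi$ are two different global solutions that are strong, spherically symmetric and mass conserving. Part (iii) answers Tao's last question when $d=4$. These examples cannot have any better integrability:

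\begin{proposition}\label{extra}
Let $d=4$. A weak solution that lies in $L^\infty_{t,\loc}L^b_x$ for some $b>2$ is of Strichartz class.
\end{proposition}

Theorem \ref{four} rests on the coincidence that $1+\frac4d$ equals the Serrin exponent $\frac d{d-2}$ when $d=4$. At this exponent $\Delta\phi+\phi^2=0$ has solutions behaving like $|x|^{-2}(\log\frac1{|x|})^{-1}$, which were studied by Aviles \cite{aviles} and which are locally square integrable. Ni and Sacks \cite{nisacks} and Terraneo \cite{terraneo} used such solutions to prove non-uniqueness for the semilinear heat equation, and (i) is the analogue of their observation. Pacard \cite{pacard} glued them together in the elliptic setting. For (ii) and (iii) we use them as the building blocks of a convex integration scheme, in the tradition of \cite{scheffer}, \cite{dls}. Other constructions of this kind for Schr\"odinger equations \cite{christ}, \cite{peng} concern the one-dimensional periodic problem, with the nonlinearity defined in a generalised sense. Here $F(u)$ is an ordinary function in $C^0_tL^1_x$. The proofs are in Section \ref{four-sec}.

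\begin{remark}
We do not know whether a non-zero weak solution can have compact support in time when $d\geq5$. By Corollary \ref{ws} such a solution must satisfy $\sup_tM(u(t))\geq M(Q)$. We also do not decide uniqueness for the \emph{defocusing} equation when $d=4$, since our building blocks need the focusing sign.
\end{remark}

\section{A smoothing effect for the inhomogeneous equation}\label{smooth-sec}

We recall the dispersive estimate
\begin{equation}\label{disp}
\|e^{it\Delta}f\|_{L^a_x}\lesssim|t|^{-d(\frac12-\frac1a)}\|f\|_{L^{a'}_x},\qquad2\leq a\leq\infty,
\end{equation}
and the endpoint Strichartz estimate \cite{keeltao}: if $\LL w=G_1+G_2$ on an interval containing $t_1$, then
\begin{equation}\label{strich}
\|w\|_{C^0_tL^2_x}+\|w\|_{L^2_tL^r_x}\lesssim\|w(t_1)\|_{L^2_x}+\|G_1\|_{L^2_tL^{r'}_x}+\|G_2\|_{L^1_tL^2_x}.
\end{equation}
For $0<h\leq\infty$ we write
$$ D_hG(t):=\int_{t-h}^te^{i(t-s)\Delta}G(s)\,ds. $$
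This section is devoted to the following estimate, in which all spacetime norms are over $\R\times\R^d$.

\begin{theorem}[Smoothing effect]\label{smthm}
Let $d\geq5$, and let $G\in L^2_tL^{p'}_x$ have compact support in time. Suppose that
$$ f:=\int_\R e^{-is\Delta}G(s)\,ds, $$
which a priori is an element of $H^{-2}_x$, belongs to $L^2_x$. Then for all $0<h<\infty$,
\begin{equation}\label{smooth}
h^{-1/2}\|D_hG\|_{L^2_tL^2_x}+\|D_\infty G-D_hG\|_{L^2_tL^r_x}\lesssim\|f\|_{L^2_x}+h^{-1/2}\|G\|_{L^2_tL^{p'}_x}.
\end{equation}
\end{theorem}

\begin{remark}
Taking $f=0$ and $h\to\infty$ gives $\|w\|_{L^2_tL^2_x}\lesssim\|\LL w\|_{L^2_tL^{p'}_x}$ for $w$ compactly supported in time. This is a time-dependent counterpart of Goldberg's theorem \cite{goldberg} on $L^2$ solutions of the Helmholtz equation with Lebesgue data whose Fourier transform vanishes on the sphere. We borrow from that work the idea of using the vanishing to cancel the worst part of a $TT^*$ kernel.
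\end{remark}

We first need a weighted form of the bilinear estimate of Keel and Tao. The proof is an adaptation of theirs \cite[Sections 4 and 5]{keeltao}.

\begin{lemma}\label{bilinear}
Let $d\geq5$, and let $k:\R\to\C$ be bounded and measurable with $|k(t)|\leq|t|$. If $G,H\in L^2_t(L^2_x\cap L^{p'}_x)$ have compact support in time, then
$$ B(G,H):=\iint k(t-s)\langle e^{i(t-s)\Delta}G(s),H(t)\rangle\,ds\,dt $$
satisfies $|B(G,H)|\lesssim\|G\|_{L^2_tL^{p'}_x}\|H\|_{L^2_tL^{p'}_x}$, with a constant independent of $k$.
\end{lemma}

\begin{proof}
Let $k_j$ be the restriction of $k$ to $2^j\leq|t|<2^{j+1}$, and let $B_j$ be the corresponding form, so that $B=\sum_{j\in\Z}B_j$. We claim that
\begin{equation}\label{bj}
|B_j(G,H)|\lesssim2^{\frac d2j(\frac1a-\frac1p)+\frac d2j(\frac1b-\frac1p)}\|G\|_{L^2_tL^{a'}_x}\|H\|_{L^2_tL^{b'}_x}
\end{equation}
whenever $(\frac1a,\frac1b)$ lies in the triangle with vertices $(0,0)$, $(\frac1r,\frac12)$ and $(\frac12,\frac1r)$. At the first vertex the factor in \eqref{bj} is $2^{j(2-d/2)}$, and the bound follows from \eqref{disp} and Young's inequality. At the second vertex the factor is $2^{3j/2}$. Here we apply \eqref{strich} to the forcing term $k_j(t-\cdot)G$ for each fixed $t$, which gives
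\begin{align*}
|B_j(G,H)|&\lesssim\int\|H(t)\|_{L^2_x}\Big(\int|k_j(t-s)|^2\|G(s)\|_{L^{r'}_x}^2\,ds\Big)^{1/2}dt\\
&\leq\|k_j\|_{L^2_t}\|G\|_{L^2_tL^{r'}_x}\|H\|_{L^2_tL^2_x},
\end{align*}
and $\|k_j\|_{L^2_t}\lesssim2^{3j/2}$. The third vertex is symmetric, and the claim follows by complex interpolation. As $d\geq5$, we have $0<\frac1p<\frac1r$, so $(\frac1p,\frac1p)$ is an \emph{interior} point of the triangle.

Let $\lambda_m(t)$ be the value at $2^{dm/2}$ of the decreasing rearrangement of $|G(t)|$. Write $G=\sum_{m\in\Z}G_m$, where $G_m$ is the restriction of $G$ to the set $\lambda_{m+1}(t)<|G(t,x)|\leq\lambda_m(t)$. At each time this set has measure $O(2^{dm/2})$. Hence, with $c_m(t):=2^{dm/(2p')}\lambda_m(t)$,
$$ \|G_m(t)\|_{L^{a'}_x}\lesssim2^{-\frac d2m(\frac1a-\frac1p)}c_m(t),\qquad\sum_mc_m(t)^{p'}\lesssim\|G(t)\|_{L^{p'}_x}^{p'}. $$
Since $p'\leq2$, the numbers $g_m:=\|c_m\|_{L^2_t}$ satisfy $\sum_mg_m^2\lesssim\|G\|_{L^2_tL^{p'}_x}^2$. Decompose $H=\sum_nH_n$ in the same way, with associated numbers $\tilde g_n$. Both series converge in $L^2_tL^2_x$, where $B_j$ is continuous. By \eqref{bj},
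$$ |B_j(G_m,H_n)|\lesssim2^{\frac d2(j-m)(\frac1a-\frac1p)+\frac d2(j-n)(\frac1b-\frac1p)}g_m\tilde g_n. $$
We may choose the signs of $\frac1a-\frac1p$ and $\frac1b-\frac1p$ independently, so the left-hand side is $O(2^{-\delta|j-m|-\delta|j-n|}g_m\tilde g_n)$ for some $\delta=\delta(d)>0$. Summing in $j,m,n$ by the Cauchy--Schwarz and Young inequalities completes the proof.
\end{proof}

We turn to Theorem \ref{smthm}. Assume for the moment that $G\in L^2_tL^2_x$ as well. We have
$$ \|D_hG(t)\|_{L^2_x}^2=\int_{t-h}^t\int_{t-h}^t\langle e^{-is\Delta}G(s),e^{-is'\Delta}G(s')\rangle\,ds\,ds'. $$
For fixed $s,s'$, the set of $t$ with $s,s'\in[t-h,t]$ has measure $h-\min(h,|s-s'|)$. Integrating in $t$, we obtain the identity
\begin{equation}\label{identity}
\begin{split}
\|D_hG\|_{L^2_tL^2_x}^2&=h\|f\|_{L^2_x}^2\\
&\quad-\iint\min(h,|s-s'|)\langle e^{i(s'-s)\Delta}G(s),G(s')\rangle\,ds\,ds'.
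\end{split}
\end{equation}
Lemma \ref{bilinear} with $k(t)=\min(h,|t|)$ therefore gives
\begin{equation}\label{recent}
\|D_hG\|_{L^2_tL^2_x}\lesssim h^{1/2}\|f\|_{L^2_x}+\|G\|_{L^2_tL^{p'}_x}\qquad\text{for all }h>0.
\end{equation}
For general $G$ we apply this to $P_{\leq N}G$, where $P_{\leq N}$ is a smooth cutoff to spatial frequencies $|\xi|\lesssim N$. This operator maps $L^{p'}_x$ to $L^2_x$, commutes with $e^{it\Delta}$, and is bounded on $L^{p'}_x$ and $L^2_x$ uniformly in $N$. Letting $N\to\infty$ and using Plancherel's theorem and Fatou's lemma, we get \eqref{recent} in general. This bounds the first term in \eqref{smooth}.

Let $K$ denote the right-hand side of \eqref{smooth}. For the second term we write
$$ D_\infty G-D_hG=\sum_{\tau=h,2h,4h,\dots}z_\tau,\qquad z_\tau:=D_{2\tau}G-D_\tau G; $$
on bounded time intervals this sum is finite. By \eqref{recent} we have $\|z_\tau\|_{L^2_tL^2_x}\lesssim\tau^{1/2}K$. The integral defining $z_\tau(t)$ involves only times $s$ with $\tau\leq t-s\leq2\tau$, and \eqref{disp} has decay $|t|^{-2}$ when $a=p$. By Young's inequality,
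$$ \|z_\tau\|_{L^2_tL^p_x}\lesssim\tau^{-1}\|G\|_{L^2_tL^{p'}_x}\leq\tau^{-1}h^{1/2}K. $$
Now $\frac1r$ is the average of $\frac12$ and $\frac1p$, so H\"older's inequality yields
$$ \|z_\tau\|_{L^2_tL^r_x}\lesssim(h/\tau)^{1/4}K. $$
This is summable in $\tau$, and Theorem \ref{smthm} is proved.

\section{Times with small defect are regular}\label{potential-sec}

The next step is a statement about the linear equation. The potential may be complex-valued.

\begin{theorem}[Rough potentials]\label{potential}
For each $d\geq5$ there is $\eta_d>0$ with the following property. Let $I$ be a compact interval and let $V=V_1+V_2$, where
$$ \|V_1\|_{L^\infty_tL^{d/2}_x(I\times\R^d)}\leq\eta_d,\qquad V_2\in L^\infty_{t,x}(I\times\R^d). $$
If $w\in L^\infty_tL^2_x(I\times\R^d)$ solves $\LL w=Vw$ in the integral sense, then $w\in C^0_tL^2_x\cap L^2_tL^r_x$. If moreover $w$ vanishes at one time, then $w=0$.
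\end{theorem}

\begin{proof}
Write $I=[t_1,t_2]$. As before, $w$ is weakly continuous, and $\|w(t)\|_{L^2_x}\leq\|w\|_{L^\infty_tL^2_x}$ for every $t\in I$. Put
$$ A:=(1+|I|\,\|V_2\|_{L^\infty_{t,x}})\|w\|_{L^\infty_tL^2_x}. $$
For $h>0$ we introduce on $I\times\R^d$ the norm
$$ \|w\|_{X_h}:=\inf\big\{h^{-1/2}\|w^\sharp\|_{L^2_tL^2_x}+\|w^\flat\|_{L^2_tL^r_x}:\ w=w^\sharp+w^\flat\big\}. $$
It is finite for our solution, as one sees by taking $w^\flat=0$.

Take any decomposition $w=w^\sharp+w^\flat$ for which both norms are finite. Let $y$ solve
$$ \LL y=V_1w^\flat+V_2w,\qquad y(t_1)=w(t_1). $$
By \eqref{strich} and H\"older's inequality,
\begin{equation}\label{ybound}
\|y\|_{C^0_tL^2_x}+\|y\|_{L^2_tL^r_x}\lesssim A+\eta_d\|w^\flat\|_{L^2_tL^r_x}.
\end{equation}
On $I$ we have $w-y=D_\infty G$, where $G:=-i1_IV_1w^\sharp$. Since $\frac1{p'}=\frac2d+\frac12$,
$$ \|G\|_{L^2_tL^{p'}_x}\leq\eta_d\|w^\sharp\|_{L^2_tL^2_x}. $$
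Furthermore
$$ f=\int_\R e^{-is\Delta}G(s)\,ds=e^{-it_2\Delta}(w(t_2)-y(t_2)) $$
belongs to $L^2_x$, and its norm is controlled by the right-hand side of \eqref{ybound}. Theorem \ref{smthm} bounds $\|w-y\|_{X_h}$, and together with \eqref{ybound} it gives
$$ \|w\|_{X_h}\lesssim A+\eta_d\big(h^{-1/2}\|w^\sharp\|_{L^2_tL^2_x}+\|w^\flat\|_{L^2_tL^r_x}\big). $$
Taking the infimum over decompositions, we get $\|w\|_{X_h}\lesssim A+\eta_d\|w\|_{X_h}$. If $\eta_d$ is small, then $\|w\|_{X_h}\lesssim A$ uniformly in $h$.

Letting $h\to0$, we find functions $w^\flat$ that are bounded in $L^2_tL^r_x$ and converge to $w$ in $L^2_tL^2_x$. Fatou's lemma shows that $w\in L^2_tL^r_x$. Hence $Vw\in L^2_tL^{r'}_x+L^1_tL^2_x$, and $w$ is continuous in $L^2_x$ by \eqref{strich}.

Finally, suppose that $w$ vanishes at a point of an interval $J\subset I$. On $J$, estimate \eqref{strich} gives
$$ \|w\|_{C^0_tL^2_x\cap L^2_tL^r_x}\lesssim(\eta_d+|J|\,\|V_2\|_{L^\infty_{t,x}})\|w\|_{C^0_tL^2_x\cap L^2_tL^r_x}. $$
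Thus $w=0$ on $J$ if $|J|$ is small enough, and finitely many such steps cover $I$.
\end{proof}

\begin{corollary}\label{small}
For each $d\geq5$ there is $\eps_d>0$ such that, for every weak solution $u$ of the focusing or defocusing equation, every time $t_*$ with $\df_u(t_*)<\eps_d$ is regular.
\end{corollary}

\begin{proof}
Choose a bounded function $g$ with $M(u(t_*)-g)\leq\eps_d$. By \eqref{defect}, we have $\|u(t)-g\|_{L^2_x}\leq2\eps_d^{1/2}$ for all $t$ in a compact interval that is a neighbourhood of $t_*$ in $I$. The function $u$ solves $\LL u=Vu$ with $V=\mp|u|^{4/d}$. Let $V_1$ be the restriction of $V$ to the set where $|u|>2\|g\|_{L^\infty_x}$, so that $V_2:=V-V_1$ is bounded. On this set $|u|\leq2|u-g|$, and so $\|V_1\|_{L^\infty_tL^{d/2}_x}\leq(4\eps_d^{1/2})^{4/d}$. Theorem \ref{potential} applies if $\eps_d$ is small.
\end{proof}

\section{Proofs of the results for $d\geq5$}\label{proof-sec}

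Write $S(J):=L^{2(d+2)/d}_{t,x}(J\times\R^d)$. To pass from $\eps_d$ to $M(Q)$ we use the following theorem.

\begin{theorem}[Dodson]\label{dodson}
Let $d\geq3$. Let $0<m<M(Q)$ in the focusing case, and $0<m<\infty$ in the defocusing case. There is $A(m)<\infty$ such that every datum of mass at most $m$ has a global Strichartz class solution $v$ with $\|v\|_{S(\R)}\leq A(m)$.
\end{theorem}

\begin{proof}
See \cite{dodson2} and \cite{dodson1} respectively. That the bound depends only on $m$ follows from scattering by the reduction to minimal-mass blowup solutions in \cite{tvz}.
\end{proof}

The next lemma is a standard consequence. It is essentially the perturbation argument used in \cite{tao} to quantise the mass lost by semi-Strichartz solutions.

\begin{lemma}[Uniform lifespan]\label{life}
Let $m$ be as in Theorem \ref{dodson}, and let $f\in L^2_x$. There is $\tau>0$ such that, whenever $M(g)\leq m$, the Strichartz class solution with datum $f+g$ at time $0$ exists on $[-\tau,\tau]$.
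\end{lemma}

\begin{proof}
Let $\delta>0$ be small depending on $m$, and choose $\tau$ so that $\|e^{it\Delta}f\|_{S([-\tau,\tau])}\leq\delta$. Let $u$ and $v$ be the maximal solutions with data $f+g$ and $g$. Divide $[0,\infty)$ into $O_m(1)$ consecutive intervals, with endpoints $0=s_0<s_1<\dots$, on each of which the $S$ norm of $v$ is at most a small constant $\sigma=\sigma(d)$. Put $Z(T):=\|u-v\|_{S([0,T])}$. If $T\leq\tau$ lies in the lifespan of $u$ and in the $n$th interval, the Strichartz estimate gives
$$ Z(T)\lesssim\delta+A(m)^{4/d}Z(s_{n-1})+\sigma^{4/d}Z(T)+Z(T)^{1+4/d}. $$
By induction on $n$ and a continuity argument, $Z(T)\lesssim_m\delta$. So the $S$ norm of $u$ stays bounded, and $u$ exists up to time $\tau$. Negative times are treated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{mainproof}

We will use twice the fact that the defect is small at a time where the mass is nearly maximal. Chen, Holmer and Shen \cite{chs} use the same device with the energy in place of the mass.

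The set of singular times is closed by definition. If $J$ is an open interval with compact closure in $I$, pick $t\in J$ with $M(u(t))>\sup_JM(u)-\eps_d$. Then $\df_u(t)<\eps_d$, and $t$ is regular by Corollary \ref{small}. So the singular set is nowhere dense.

Now let $\df_u(t_*)<M(Q)$. By \eqref{defect} there are $m<M(Q)$ and a compact interval $J$, which is a neighbourhood of $t_*$ in $I$, such that $M(u(s)-u(t_*))\leq m$ for all $s\in J$. We apply Lemma \ref{life} with $f=u(t_*)$ and shrink $J$ until $|J|\leq\tau$. Then for every $s\in J$ there is a Strichartz class solution $v_s$ on all of $J$ with $v_s(s)=u(s)$.

Let $\Sigma$ be the set of singular times of the restriction $u|_J$. It suffices to show that $\Sigma$ is empty, so suppose that it is not. Given $s\in J\setminus\Sigma$, let $s'$ be a point of the compact set $\Sigma$ nearest to $s$. On the half-open interval from $s$ to $s'$ the solution $u$ is of Strichartz class, and hence equals $v_s$. By weak continuity $u(s')=v_s(s')$. Since $v_s$ conserves mass, $M(u(s'))=M(u(s))$. It follows that
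$$ \sup_{t\in J}M(u(t))=\sup_{t\in\Sigma}M(u(t)). $$
We may therefore pick $t_1\in\Sigma$ with $M(u(t_1))>\sup_JM(u)-\eps_d$. The defect of $u|_J$ at $t_1$ is then less than $\eps_d$, so $t_1$ is regular by Corollary \ref{small}. This contradiction proves the theorem.

\subsection{Proof of Theorem \ref{uncond}}

Condition (i) implies (ii) by definition, and implies (iii) by mass conservation. Each of (ii) and (iii) implies (iv), which implies (v). If (v) holds, then all times are regular by Theorem \ref{main}, and this is (i).

\subsection{Proof of Theorem \ref{semi}}

The solution of Theorem \ref{taothm}(a) is semi-strong, and every semi-strong solution satisfies \eqref{onesided}. Conversely, suppose that $u$ satisfies \eqref{onesided}, and let $t_0\leq t<\sup I$. Theorem \ref{main}, applied to the restriction of $u$ to $I\cap[t,\infty)$, shows that $u$ is of Strichartz class on some $[t,t+\eps)$. The same reasoning applies to the left of $t_0$. So $u$ is semi-Strichartz, and Theorem \ref{taothm}(a) identifies it.

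For $t\geq t_0$ the mass of the global solution is non-increasing and right-continuous. Its defect at a time $t>t_0$ is thus the size of the downward jump of the mass at $t$. By Theorem \ref{main} there are at most $M(u_0)/M(Q)$ singular times $t>t_0$, and likewise for $t<t_0$.

\subsection{Proof of Corollary \ref{ws}}

Let $v$ be the maximal Strichartz class solution. In the common interval of definition, the set of $t$ with $u(t)=v(t)$ contains $t_0$ and is closed by weak continuity. At any such time $M(u(t))=M(u_0)$, so $\df_u(t)<M(Q)$ and $t$ is regular. By uniqueness in the Strichartz class the set is also open, and so it is the whole interval.

\subsection{Proof of Theorem \ref{other}}

In the defocusing case Lemma \ref{life} holds for all finite $m$. The defect is always finite, so the argument of Section \ref{mainproof} shows that every time is regular. With Theorem \ref{dodson} this gives (i).

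For (ii) we may assume that $I$ is compact. Let $u,\tilde u$ be the two solutions, and put $\rho:=|u|+|\tilde u|$. The difference $w:=u-\tilde u$ lies in $C^0_tL^2_x$ and solves $\LL w=Vw$ for some $V$ with $|V|\lesssim_{\alpha,\mu}\rho^\alpha$. By Sobolev embedding $\rho\in C^0_tL^b_x$, where $b:=\frac{2d}{d-2s}\geq\frac{\alpha d}2$. For $K\geq1$ we have
$$ \int_{\rho>K}|V|^{d/2}\,dx\lesssim_{\alpha,\mu}\int_{\rho>K}\rho^b\,dx. $$
The right-hand side tends to zero as $K\to\infty$, uniformly in $t$, because $\{\rho(t):t\in I\}$ is compact in $L^b_x$. Theorem \ref{potential} with $V_1:=V1_{\rho>K}$ now gives $w=0$.

\section{Singular solutions in four dimensions}\label{four-sec}

From now on $d=4$. We write
$$ E(U):=\LL U+|U|U $$
for the error made by an approximate solution $U$, and $B$ for the open unit ball of $\R^4$. If $u\in C^0_tL^2_x$ and $E(u)=0$ in the sense of distributions, then $u$ is a strong solution. Indeed $u\in C^1_tH^{-3}_x$, and \eqref{integral} follows by differentiating $e^{-it\Delta}u(t)$.

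The building blocks are localised versions of the singular solutions in \cite{aviles}. Each one produces a source term of size $|q|$ at a cost in mass of $O(|q|)$.

\begin{lemma}[Building blocks]\label{blocks}
There are a non-zero, non-negative radial function $\psi\in C^\infty_c(B)$ and radial functions $W_q\in L^2_x(\R^4)$ supported in $\{|x|\leq\frac12\}$, for $q\in\C$ with $|q|\leq\frac14$, with these properties:
\begin{itemize}
\item[(i)] $q\mapsto W_q$ is continuous in $L^2_x$, and $M(W_q)\lesssim|q|$;
\item[(ii)] $|W_q(x)-W_{\tilde q}(x)|\lesssim|q-\tilde q|\,|x|^{-2}$, and $W_0=0$;
\item[(iii)] $\Delta W_q+|W_q|W_q=q\psi+R_q$ in the sense of distributions on $\R^4$, where $|R_q(x)|\lesssim|q|^2|x|^{-2}1_B(x)$;
\item[(iv)] $W_q\notin L^4_x$ if $q\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
With $s:=\log\frac1{|x|}$, one computes for $x\neq0$ that
\begin{equation}\label{emden}
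\Delta(|x|^{-2}a(s))=|x|^{-4}(a''(s)+2a'(s)).
\end{equation}
So we consider the equation $a''+2a'+a^2=0$. In terms of $y:=-a'/a^2$ it becomes the system
$$ (1/a)'=y,\qquad y'=1-2y+2ay^2. $$
We solve this with $a(0)=\frac14$ and $y(0)=\frac34$. As long as $0<a\leq\frac14$, we have $y'>0$ when $y=\frac12$ and $y'<0$ when $y=1$. Hence the solution exists for all $s\geq0$, with $\frac12\leq y\leq1$, and $a$ decreases to zero.

For $0<q\leq\frac14$ put $a_q(s):=a(\sigma+s)$, where $a(\sigma)=q$. Then for $s\geq0$,
\begin{equation}\label{abounds}
\frac q{1+qs}\leq a_q(s)\leq\frac q{1+qs/2},\qquad|a_q'(s)|,\ |a_q''(s)|\leq q^2,
\end{equation}
and $\partial_qa_q(s)=a'(\sigma+s)/a'(\sigma)$ lies in $(0,2]$. For complex $q$ put $a_q:=\frac q{|q|}a_{|q|}$, with $a_0:=0$. Then $a_q''+2a_q'+|a_q|a_q=0$, and $|a_q(s)-a_{\tilde q}(s)|\lesssim|q-\tilde q|$ uniformly in $s\geq0$.

Recall that $\Delta|x|^{-2}=-4\pi^2\delta_0$. Take a smooth radial $\psi\geq0$ supported in $\{\frac14\leq|x|\leq\frac12\}$ with $\int\psi=4\pi^2$, and let
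$$ \Gamma:=|x|^{-2}-\frac1{4\pi^2}|x|^{-2}*\psi. $$
Then $\Delta\Gamma=\psi$ away from the origin. By Newton's theorem, $\Gamma=0$ for $|x|\geq\frac12$, and $\Gamma=|x|^{-2}-c$ for $|x|\leq\frac14$ with $c$ a constant. We define
$$ W_q(x):=\Gamma(x)\,a_q\Big(\log\frac1{|x|}\Big) $$
on $B$, extended by zero. Property (ii) is immediate, and (iv) follows from the lower bound in \eqref{abounds}. From the upper bound,
$$ M(W_q)\lesssim\int_0^\infty\frac{|q|^2}{(1+|q|s/2)^2}\,ds=2|q|. $$
Continuity in $q$ follows by dominated convergence, as $|a_q|\leq a_{1/4}$. This gives (i).

It remains to check (iii). On $\frac14\leq|x|\leq\frac12$ we have $W_q=q\Gamma+O(|q|^2)$ in $C^2$, and the claim follows there. On $0<|x|\leq\frac14$ we have $W_q=\Phi-ca_q(s)$, where $\Phi:=|x|^{-2}a_q(s)$ solves $\Delta\Phi+|\Phi|\Phi=0$ by \eqref{emden}. By \eqref{abounds}, both $\Delta(a_q(s))$ and $|W_q|W_q-|\Phi|\Phi$ are $O(|q|^2|x|^{-2})$. Finally, $|W_q|+|x||\nabla W_q|=o(|x|^{-2})$ as $x\to0$. The boundary terms in Green's formula on small spheres therefore tend to zero, and $\Delta W_q$ has no additional term supported at the origin.
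\end{proof}

The next lemma uses many small blocks to remove a fixed fraction of a given error. In it and below, $\Omega$ is an open subset of $\R\times\R^4$ whose projection to the time axis is bounded.

\begin{lemma}[Reducing the error]\label{step}
There is an absolute constant $0<\theta<1$ such that, for all $e\in C^\infty_c(\Omega)$ and $\eta>0$, there is $w\in C^\infty_c(\Omega)$ with
\begin{gather*}
\|e+E(w)\|_{L^\infty_tL^1_x}\leq\theta\|e\|_{L^\infty_tL^1_x}+\eta,\\
\|w\|_{L^\infty_tL^2_x}^2\lesssim\|e\|_{L^\infty_tL^1_x},\qquad\|w\|_{L^\infty_tL^1_x}\leq\eta.
\end{gather*}
\end{lemma}

\begin{proof}
We may assume $e\neq0$. For small $\ell>0$, tile $\R^4$ by the cubes of side $2\ell$ centred at $x_n:=2\ell n$, $n\in\Z^4$. Let $e_\ell(t,x):=e(t,x_n)$ on the $n$th cube, so that $\|e-e_\ell\|_{L^\infty_tL^1_x}=O_e(\ell)$. With $\kappa:=1/\|\psi\|_{L^\infty_x}$, put
$$ q_n(t):=-\kappa\ell^4e(t,x_n),\qquad w^\circ(t,x):=\sum_n\ell^{-2}W_{q_n(t)}\Big(\frac{x-x_n}\ell\Big). $$
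There are $O_e(\ell^{-4})$ non-zero summands, and their supports are disjoint. For small $\ell$ the function $w^\circ$ is well defined, lies in $C^0_tL^2_x$, and has compact support in $\Omega$. By Lemma \ref{blocks}(i) and (ii),
\begin{gather*}
M(w^\circ(t))\lesssim\sum_n|q_n(t)|\lesssim\|e_\ell(t)\|_{L^1_x},\\
\|w^\circ\|_{L^\infty_tL^1_x}+\|\partial_tw^\circ\|_{L^\infty_tL^1_x}\lesssim\ell^2\sum_n(\|q_n\|_{L^\infty_t}+\|q_n'\|_{L^\infty_t})=O_e(\ell^2).
\end{gather*}
By Lemma \ref{blocks}(iii),
$$ e_\ell+\Delta w^\circ+|w^\circ|w^\circ=e_\ell\Big(1-\kappa\sum_n\psi\Big(\frac{x-x_n}\ell\Big)\Big)+R, $$
where $\|R(t)\|_{L^1_x}\lesssim\sum_n|q_n(t)|^2=O_e(\ell^4)$. As $0\leq\kappa\psi\leq1$, the first term on the right has $L^1_x$ norm exactly $\theta\|e_\ell(t)\|_{L^1_x}$, with $\theta:=1-\frac\kappa{16}\int\psi$. So for small $\ell$ the function $w^\circ$ obeys the three required bounds, with $\eta/2$ in place of $\eta$.

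Now let $w:=w^\circ*\varphi$, where $\varphi$ is a non-negative spacetime mollifier at a very small scale. This does not increase either norm of $w^\circ$, and
$$ e+E(w)=(e+E(w^\circ))*\varphi+(e-e*\varphi)+\big(|w|w-(|w^\circ|w^\circ)*\varphi\big). $$
The last two terms tend to zero in $L^\infty_tL^1_x$ with the scale of $\varphi$, since $w^\circ\in C^0_tL^2_x$ and $|w^\circ|w^\circ\in C^0_tL^1_x$ have compact support. The lemma follows.
\end{proof}

Let $\mathcal E(\Omega)$ be the closure of $C^\infty_c(\Omega)$ in $L^\infty_tL^1_x$. By mollification, it contains every element of $C^0_tL^1_x$ with compact support in $\Omega$.

\begin{proposition}[Correcting approximate solutions]\label{hprin}
Let $U\in C^0_tL^2_x(\R\times\R^4)$ satisfy $E(U)\in\mathcal E(\Omega)$, and let $\eta>0$. There is a global strong solution $u$, equal to $U$ outside $\Omega$, such that
$$ \|u-U\|_{L^\infty_tL^1_x}\leq\eta,\qquad\|u-U\|_{L^\infty_tL^2_x}^2\lesssim\|E(U)\|_{L^\infty_tL^1_x}. $$
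\end{proposition}

\begin{proof}
Let $\Lambda:=\|E(U)\|_{L^\infty_tL^1_x}$, which we may assume is positive, and put $\theta':=\frac{1+\theta}2$. For a small $\eta'>0$, choose $e\in C^\infty_c(\Omega)$ within $\eta'$ of $E(U)$, and take $w$ from Lemma \ref{step} with parameter $\eta'$. Since
$$ \big||U+w|(U+w)-|U|U-|w|w\big|\leq2|U||w|, $$
we have
$$ \|E(U+w)\|_{L^\infty_tL^1_x}\leq\theta\Lambda+3\eta'+2\|Uw\|_{L^\infty_tL^1_x}. $$
Let $J$ be a compact interval containing the time projection of $\Omega$. For any $K>0$,
$$ \|Uw\|_{L^\infty_tL^1_x}\lesssim(\Lambda+\eta')^{1/2}\sup_{t\in J}\|U(t)1_{|U(t)|>K}\|_{L^2_x}+K\eta'. $$
The supremum tends to zero as $K\to\infty$, because $\{U(t):t\in J\}$ is compact in $L^2_x$. Choosing first $K$ large and then $\eta'$ small, we obtain
$$ \|E(U+w)\|_{L^\infty_tL^1_x}\leq\theta'\Lambda,\qquad\|w\|_{L^\infty_tL^2_x}^2\lesssim\Lambda, $$
with $\|w\|_{L^\infty_tL^1_x}$ as small as we wish. Also $E(U+w)-E(U)$ lies in $C^0_tL^1_x$ and has compact support in $\Omega$, so $E(U+w)\in\mathcal E(\Omega)$.

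Iterating, we find $w_1,w_2,\ldots\in C^\infty_c(\Omega)$ with
\begin{gather*}
\|w_n\|_{L^\infty_tL^2_x}^2\lesssim(\theta')^n\Lambda,\qquad\|w_n\|_{L^\infty_tL^1_x}\leq2^{-n}\eta,\\
\|E(U+w_1+\dots+w_n)\|_{L^\infty_tL^1_x}\leq(\theta')^n\Lambda.
\end{gather*}
The series $u:=U+\sum_nw_n$ converges in $L^2_x$ uniformly in time. Hence the nonlinear terms converge in $L^1_x$ locally uniformly in time, and $E(u)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{four}}

For (i), let $q>0$ be small. We look for a solution of $\Delta\phi+|\phi|\phi=\phi$ of the form $\phi=W_q+z$. By Lemma \ref{blocks}(iii), it suffices to solve
$$ z=(1-\Delta)^{-1}\big[q\psi+R_q-W_q+|W_q+z|(W_q+z)-|W_q|W_q\big]. $$
By Sobolev embedding, $(1-\Delta)^{-1}$ maps $L^{4/3}_x$ to $L^2_x\cap L^4_x$. Since $|x|^{-2}\in L^{4/3}(B)$, we have $\|q\psi+R_q-W_q\|_{L^{4/3}_x}\lesssim q$. Moreover
\begin{multline*}
\big\||W_q+z|(W_q+z)-|W_q+\tilde z|(W_q+\tilde z)\big\|_{L^{4/3}_x}\\
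\lesssim(q^{1/2}+\|z\|_{L^2_x}+\|\tilde z\|_{L^2_x})\|z-\tilde z\|_{L^4_x}.
\end{multline*}
The contraction mapping theorem gives a radial solution $z$ of norm $O(q)$ in $L^2_x\cap L^4_x$. Then $M(\phi)\lesssim q$, and $e^{it}\phi$ is a strong solution. By Lemma \ref{blocks}(iv) we have $\phi\notin L^4_x$. As $r=4$, no time is regular.

For (ii) we may take $t_0=0$. We first build a global approximate solution by switching off the nonlinearity for a while. By the Strichartz estimate, $e^{it\Delta}u_0\in L^3_{t,x}(\R\times\R^4)$. If $0<\tau<\frac12$ is small, its norm is therefore small on $T\times\R^4$, where
$$ T:=\{|t|\leq2\tau\}\cup\{|t|\geq1/\tau\}. $$
Let $\chi:\R\to[0,1]$ be continuous, supported in $T$, and equal to $1$ for $|t|\leq\tau$ and for $|t|\geq2/\tau$. The usual contraction argument in $L^3_{t,x}(T\times\R^4)$ produces a global solution $U\in C^0_tL^2_x$ of
$$ \LL U+\chi(t)|U|U=0,\qquad U(0)=u_0. $$
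Its error $E(U)=(1-\chi)|U|U$ lies in $C^0_tL^1_x$ and vanishes unless $\tau\leq|t|\leq2/\tau$. So $E(U)\in\mathcal E(\Omega)$ for $\Omega:=\{0<|t|<3/\tau\}\times\R^4$.

Fix $g\in C^\infty_c(\Omega)$ with $\|g\|_{L^\infty_tL^1_x}=1$. For each $n\in\Z$ we also have $E(U+ng)\in\mathcal E(\Omega)$. Proposition \ref{hprin} gives global strong solutions $u_n$ with $\|u_n-U-ng\|_{L^\infty_tL^1_x}\leq\frac13$, and these are pairwise distinct. All the corrections vanish at $t=0$, so $u_n(0)=u_0$.

For (iii), take a non-empty open ball $\Omega'$ with closure in $\Omega$ and a non-zero $g\in C^\infty_c(\Omega')$. For small $\lambda>0$ we apply Proposition \ref{hprin} on $\Omega'$ with $U:=\lambda g$ and $\eta:=\frac12\|U\|_{L^\infty_tL^1_x}$. The resulting solution is non-zero and supported in the closure of $\Omega'$. Since $\|E(U)\|_{L^\infty_tL^1_x}=O_g(\lambda)$, its mass is $O_g(\lambda)$ at all times.

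\subsection{Proof of Proposition \ref{extra}}

We may assume that $I$ is compact and, by interpolation with $L^2_x$, that $2<b<4$. Put $\gamma:=4/b\in(1,2)$ and $\frac1c:=\frac12-\frac1b$, so that \eqref{disp} has decay $|t|^{-\gamma}$ when $a=c$.

We repeat the proof of Theorem \ref{smthm} for $G\in L^2_tL^{c'}_x$. Lemma \ref{bilinear} is no longer needed: since
$$ \int_\R\min(h,|t|)|t|^{-\gamma}\,dt\lesssim_bh^{2-\gamma}, $$
Young's inequality controls the last term of \eqref{identity}. With
$$ K:=\|f\|_{L^2_x}+h^{(1-\gamma)/2}\|G\|_{L^2_tL^{c'}_x} $$
we obtain, for $\tau\geq h$,
$$ \|D_\tau G\|_{L^2_tL^2_x}\lesssim_b\tau^{1/2}K,\qquad\|z_\tau\|_{L^2_tL^c_x}\lesssim\tau^{1-\gamma}h^{(\gamma-1)/2}K. $$
As $\frac14=(1-\frac1\gamma)\frac12+\frac1\gamma\cdot\frac1c$, H\"older's inequality gives $\|z_\tau\|_{L^2_tL^4_x}\lesssim_b(h/\tau)^{(\gamma-1)/(2\gamma)}K$. Summing in $\tau$, we get $\|D_\infty G\|_{X_h}\lesssim_bK$.

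Now follow the proof of Theorem \ref{potential} with $w=u$, $V=-|u|$ and $V_1:=V1_{|u|>N}$. This time $\|G\|_{L^2_tL^{c'}_x}\leq\|u\|_{L^\infty_tL^b_x}\|w^\sharp\|_{L^2_tL^2_x}$, and we arrive at
$$ \|u\|_{X_h}\lesssim_bA+\big(\|V_1\|_{L^\infty_tL^2_x}+h^{1-\gamma/2}\|u\|_{L^\infty_tL^b_x}\big)\|u\|_{X_h}. $$
We have $\|V_1(t)\|_{L^2_x}^2\leq N^{2-b}\|u(t)\|_{L^b_x}^b$. So if we fix $N$ large, the last term can be absorbed for all small $h$. Letting $h\to0$ as before gives $u\in C^0_tL^2_x\cap L^2_tL^4_x$.

\end{document}
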